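\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sE}{\mathsf{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Direct Cauchy Theorem in Widom Domains:\\
a Metric Criterion and the Critical Smoothness of Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for the Direct Cauchy Theorem (DCT) in the complement of a regular compact set $E\subset\bbR$. It involves only the $L^1(E)$ norms of rational functions with poles in small gaps. We then show that no criterion can be given in terms of the order of magnitude of lengths, harmonic measures or the Green function. These quantities are preserved, up to constant factors, by $C^s$ diffeomorphisms of the axis for every $s>1$. DCT is preserved for $s>2$, but not for any $s<2$. As a consequence, an arbitrarily small deformation of a spectrum on which no reflectionless Jacobi matrix is almost periodic can produce a spectrum on which all of them are.
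\end{abstract}

\section{Introduction}

Much of the finite gap theory of Jacobi matrices and Chebyshev polynomials extends to infinitely many gaps under two hypotheses: the Widom condition and the Direct Cauchy Theorem \cite{SY,CSYZ}. The first is the convergence of an explicit series. This paper is about the nature of the second. We start with the definitions.

Throughout, $E=[b_0,a_0]\setminus\bigcup_{j\ge1}(a_j,b_j)$ is a compact set such that $\Omega=\bar\bbC\setminus E$ is regular for the Dirichlet problem. Let $G(z,p)=G_E(z,p)$ be its Green function and $\omega(dx,p)=\omega_E(dx,p)$ its harmonic measure. We omit $p$ when $p=\infty$. The maximum of $G$ on the gap $(a_j,b_j)$ is attained at a critical point $c_j$, and $\Omega$ is of \emph{Widom type} if
\begin{equation}\label{widom}
\sum_{j\ge1}G(c_j)<\infty .
\end{equation}
An analytic function $F$ in $\Omega$ is of \emph{Smirnov class} if its lift to the universal covering disk is a bounded function divided by a bounded outer function. We write $F_\pm(x)=F(x\pm i0)$.

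\begin{definition}
Let $\Omega$ be of Widom type. The space $E^1_0(\Omega)$ consists of the Smirnov class functions with $F(z)=-A(F)/z+\dots$ at infinity and
\[
\|F\|=\frac1{2\pi}\int_E(|F_+|+|F_-|)\,dx<\infty .
\]
The \emph{Direct Cauchy Theorem} (DCT) holds in $\Omega$ if
\begin{equation}\label{dct}
A(F)=\frac1{2\pi i}\int_E(F_+-F_-)\,dx\qquad\text{for all }F\in E^1_0(\Omega).
\end{equation}
\end{definition}

Let $J(E)$ be the set of two-sided Jacobi matrices with spectrum $E$ that are reflectionless, that is, whose diagonal resolvent entries are purely imaginary a.e.\ on $E$. The numbers $\omega(E\cap[b_0,a_j])$, $j\ge1$, are the \emph{frequencies} of $E$. They are called independent if no nontrivial finite integer combination of them is an integer.

\begin{theorem}[Sodin--Yuditskii \cite{SY}, Volberg--Yuditskii \cite{VY}]\label{known}
Let $\Omega$ be of Widom type. If DCT holds, then every $J\in J(E)$ is almost periodic. If DCT fails, the frequencies are independent, and all $J\in J(E)$ have purely absolutely continuous spectrum, then no $J\in J(E)$ is almost periodic.
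\end{theorem}

So one would like to recognize DCT from the set $E$. Both \eqref{widom} and DCT hold if $E$ is homogeneous, that is, if $|E\cap(x-\delta,x+\delta)|\ge c\delta$ for $x\in E$ and $0<\delta<1$ \cite{SY}. Yuditskii \cite{Y11} showed by examples that homogeneity is not necessary, and that weak homogeneity (positive upper density at every point of $E$) is not sufficient in a Widom domain. The known equivalent forms of DCT \cite{Ha,SY,Y11} concern Hardy spaces in $\Omega$ or the Abel map. The lack of a geometric description is pointed out in \cite{Ch} and \cite{CSZ}. Two questions arise.
\begin{itemize}
\item Can DCT be expressed through $E$ alone, with no function theory in $\Omega$?
\item Can this be done by a condition of the same kind as \eqref{widom} or homogeneity, in which only orders of magnitude matter?
\end{itemize}

The answer to the first question is positive. Put
\begin{equation}\label{mn}
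m_n(E)=\inf\int_E\Big|\sum_{j>n}\frac{r_j}{t-x_j}\Big|\,dt,
\qquad m(E)=\lim_{n\to\infty}m_n(E),
\end{equation}
where the infimum is over finite sums with $x_j\in(a_j,b_j)$, $r_j\in\bbR$ and $\sum r_j=1$. The sequence $m_n(E)$ is nondecreasing. If there are only finitely many gaps, we set $m(E)=\infty$.

\begin{theorem}\label{thA}
The domain $\Omega$ is of Widom type if and only if $m(E)>0$. It is of Widom type with DCT if and only if $m(E)=\infty$.
\end{theorem}

The answer to the second question is negative, and this is our main result. By a \emph{deformation} of class $C^s$ we mean an increasing $C^s$ diffeomorphism of $\bbR$ that is the identity outside a bounded interval.

\begin{theorem}\label{thB}
\begin{itemize}
\item[(i)] For $s>1$, deformations of class $C^s$ preserve the class of Widom domains.
\item[(ii)] For $s>2$, they preserve the class of Widom domains with DCT.
\item[(iii)] There are a set $E$, consisting of the origin and a system of intervals accumulating only at the origin, and deformations $f_\nu$, tending to the identity in $C^s$ for every $s<2$, with the following properties. The complements of $E$ and of all $f_\nu(E)$ are of Widom type. DCT fails for $E$ and holds for every $f_\nu(E)$. No matrix in $J(E)$ is almost periodic, and all matrices in $J(f_\nu(E))$ are.
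\end{itemize}
\end{theorem}

By Theorem \ref{thG} below, $f_\nu$ changes distances, harmonic measures and values of the Green function (at real points and poles) by factors that tend to $1$ uniformly. Hence no condition that is insensitive to such factors can be equivalent to DCT. In particular, no bi-Lipschitz invariant condition can be, and homogeneity and weak homogeneity are two instances of this. We do not decide the case $s=2$.

Theorem \ref{thA} is proved in Sect.~\ref{s2}, by solving the extremal problem of \cite{Y11} in terms of $m(E)$. Parts (i) and (ii) of Theorem \ref{thB} are proved in Sects.~\ref{s3} and \ref{s4}, and part (iii) in the last two sections. There we use the reduction to entire functions found in \cite{Y11}. A sharp stability question of a similar kind, for the type problem, was solved by Borichev and Sodin \cite{BS}.

\section{The $L^1$ extremal problem and rational functions}\label{s2}

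We use the following facts about a Widom domain, see \cite{P76,SY,VY}.
\begin{itemize}
\item[(W1)] $d\omega=\rho\,dx$, where $\rho\ge c>0$ on $E$ and $\int_E\rho\log\rho\,dx<\infty$. The function $R(z)=\int(t-z)^{-1}d\omega(t)$ satisfies $R_\pm=\pm i\pi\rho$ a.e.\ on $E$. Its zeros are the points $c_j$ and $\infty$, and they are simple.
\item[(W2)] The Cauchy transform of a positive measure on $E$ is of Smirnov class and has no singular inner factor.
\item[(W3)] An analytic function $F$ is of Smirnov class if and only if $\log|F(z)|\le\int\varphi\,d\omega(\cdot,z)$ for some $\varphi\in L^1(\omega)$. One may then take $\varphi=\log^+\max|F_\pm|$.
\end{itemize}
We call $F$ \emph{symmetric} if $F(\bar z)=\overline{F(z)}$. In this case $\|F\|=\frac1\pi\int_E|F_+|$, and \eqref{dct} reads $A(F)=\frac1\pi\int_E\Im F_+$. Let
\[
M=\inf\{\|F\|:F\in E^1_0(\Omega),\ A(F)=1\}.
\]
By \cite[Sect.~2]{Y11}, the infimum is attained, $0<M\le1$, and DCT holds if and only if $M=1$. We fix an extremal function $H$. After symmetrization we may assume that $H$ is symmetric.

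\begin{theorem}\label{thM}
In every Widom domain $M=\tanh\big(m(E)/4\big)$.
\end{theorem}

Both sides will be compared with an extremal problem for bounded functions. That such problems govern DCT is a discovery of Hayashi, see \cite{Ha}. The substitution in the next lemma is the one Pommerenke used for the analytic capacity of linear sets \cite{P60}. It also underlies the Akhiezer--Krein approach to $L^1$ problems; compare \cite{Y14}, where a formula of similar shape is obtained for entire functions in the presence of DCT.

For a nonempty set $X$ of points in the gaps, let $\mu(X)$ be the infimum of $\int_E|\sum r_x/(t-x)|\,dt$ over finite real sums with $x\in X$ and $\sum r_x=1$. Let $\gamma(X)$ be the supremum of $h(\infty)$ over symmetric analytic functions in $\Omega$ with $|h|\le1$ and $h|_X=0$.

\begin{lemma}\label{lstrip}
For every $E$ we have $\gamma(X)=\tanh(\mu(X)/4)$.
\end{lemma}

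\begin{proof}
By the Hahn--Banach theorem, $\mu(X)$ is the largest $\kappa$ for which there is a real function $\sigma$ with $|\sigma|\le1$ and $\int_E\sigma(t)(t-x)^{-1}dt=\kappa$ for all $x\in X$. The symmetric functions with $|h|<1$ are the functions $h=\tanh(S/2)$, where $S$ is symmetric and $|\Im S|<\pi/2$. By the Poisson formula for $\Im S$, these $S$ are exactly
\[
S(z)=S(\infty)-\frac12\int_E\frac{\sigma(t)\,dt}{t-z},\qquad S(\infty)\in\bbR,\quad -1\le\sigma\le1 .
\]
Here $h$ vanishes on $X$ if and only if the integral equals $\kappa=2S(\infty)$ on $X$. Then $h(\infty)=\tanh(\kappa/4)$.
\end{proof}

Now let $\Omega$ be of Widom type, and allow $X$ to be empty. Let $\cE(X)$ be the real linear span of the symmetric functions in $E^1_0(\Omega)$ and the fractions $1/(x-z)$, $x\in X$. Put $M(X)=\inf\{\|F\|:F\in\cE(X),\ A(F)=1\}$.

\begin{lemma}\label{ldual}
If $M(X)>0$, there is a symmetric analytic function $h$ in $\Omega$ such that $|h|\le1$, $h(\infty)=M(X)$, $h|_X=0$, and
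\begin{equation}\label{dual}
M(X)A(F)=\frac1\pi\int_E\Im(h_+F_+)\,dx,\qquad F\in\cE(X).
\end{equation}
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, \eqref{dual} holds with some function $a+ib$ of modulus at most $1$ in place of $h_+$. For real $v\in L^2(E)$ put $C_v(z)=\frac1\pi\int_E v(t)(t-z)^{-1}dt$. By (W2), $C_v\in\cE(X)$. Its boundary value is $\cH v+iv$, where the Hilbert transform $\cH$ is antisymmetric. Substituting $F=C_v$ gives
\[
M(X)\int_E v=\int_E(av+b\,\cH v)=\int_Ev\,(a-\cH b).
\]
Thus $a+ib=h_+$ for $h=M(X)+C_b$, and $|h|\le1$ in $\Omega$ by (W2) and (W3). Substituting $F=1/(x-z)$ gives $M(X)=-C_b(x)$, that is, $h(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thM}]
We may assume that there are infinitely many gaps. Let $h$ be symmetric, $|h|\le1$, and $h(c_j)=0$ for $j>n$. Choose real numbers $s_j$ such that
\[
F=Hh-\sum_{j\le n}s_j\frac{R(z)}{z-c_j}
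\]
vanishes at all critical points. By (W1) and (W2), $F/R$ is of Smirnov class and is integrable with respect to $\omega$. Hence its value at infinity is $\int\Re(F/R)_+\,d\omega$, which is \eqref{dct} for $F$. For $R(z)/(z-c_j)$ both sides of \eqref{dct} vanish, because $R(c_j)=0$. So \eqref{dct} holds for $Hh$, and $h(\infty)\le\|Hh\|\le M$. Lemma \ref{lstrip} now gives $\tanh(m_n(E)/4)\le M$.

Conversely, choose $X_n$ with one point in each gap of index $j>n$ so that $\mu(X_n)\le m_n(E)+1/n$. By the two lemmas, $\tanh(\mu(X_n)/4)\ge M(X_n)$. It remains to show that $\liminf M(X_n)\ge M$.

Take $F_n\in\cE(X_n)$ with $A(F_n)=1$ and $\|F_n\|\le M(X_n)+1/n$, and lift everything to the disk, with the origin over $\infty$. Let $B_n$ be the Blaschke product over the poles of $F_n$, with $B_n(0)>0$. Then $B_n(0)\ge\exp(-\sum_{j>n}G(c_j))$, so $B_n\to1$ locally uniformly. If $\Phi$ is the outer function of modulus $\pi\rho$, then $F_nB_n/\Phi$ has norm $\|F_n\|$ in $H^1$. Therefore a subsequence of $F_n$ converges to a function $F\in E^1_0(\Omega)$ with $A(F)=1$ and $\|F\|\le\liminf M(X_n)$.
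\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
If \eqref{widom} fails, a bounded analytic function that vanishes at all $c_j$ with $j>n$ vanishes identically. Then $m_n(E)=0$ for all $n$ by Lemma \ref{lstrip}. If \eqref{widom} holds, apply Theorem \ref{thM}.
\end{proof}

\section{Smooth deformations and the Widom condition}\label{s3}

Green functions of perturbed elliptic operators were compared by Ancona \cite{An} under a coercivity assumption. We need a comparison that does not depend on the set.

\begin{theorem}\label{thG}
Let $f$ be a deformation of class $C^{1+\alpha}$, $0<\alpha<1$. There is $\kappa=\kappa(f)$ such that, for every $E$, the complement of $f(E)$ is regular and
\begin{equation}\label{Gcomp}
\kappa^{-1}G_E(p,q)\le G_{f(E)}(f(p),f(q))\le\kappa\,G_E(p,q),\qquad p,q\in\bar\bbR\setminus E .
\end{equation}
If $\bar\bbC\setminus E$ is of Widom type, then so is $\bar\bbC\setminus f(E)$, and for Borel sets $Y\subset E$
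\begin{equation}\label{wcomp}
\kappa^{-1}\omega_E(Y,p)\le\omega_{f(E)}(f(Y),f(p))\le\kappa\,\omega_E(Y,p).
\end{equation}
Moreover, $\kappa\to1$ as $f\to\mathrm{id}$ in $C^{1+\alpha}$ with $f-\mathrm{id}$ supported in a fixed interval.
\end{theorem}

\begin{proof}
By approximation it suffices to prove \eqref{Gcomp} for a finite union of intervals, a smooth $f$, and finite $p\ne q$. Join $f$ to the identity by $f_t=(1-t)\,\mathrm{id}+tf$. The velocity fields $(f-\mathrm{id})\circ f_t^{-1}$ are bounded in $C^{1+\alpha}$ and supported in a fixed interval. So it is enough to show that, for such a field $v$ and $\phi_\tau=\mathrm{id}+\tau v$,
\begin{equation}\label{dG}
|\dot G|\le C\|v\|_{C^{1+\alpha}}G(p,q),\qquad
\dot G:=\frac d{d\tau}\Big|_{\tau=0}G_{\phi_\tau(E)}(\phi_\tau(p),\phi_\tau(q)).
\end{equation}

Put $\mu_p=\delta_p-\omega(\cdot,p)$. We use the Hadamard--Schiffer variational formula \cite{Sch} in the form
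\begin{equation}\label{schiffer}
\dot G=-\iint\frac{v(x)-v(y)}{x-y}\,d\mu_p(x)\,d\mu_q(y).
\end{equation}
To verify it, note that $G(p,q)$ is the mutual logarithmic energy of $\mu_p$ and $\mu_q$, and that their potentials are constant on $E$. On $\phi_\tau(E)$ the potential of $(\phi_\tau)_*\mu_p$ is constant up to a term that is $O(\tau)$ in $C^1$. Hence this measure differs from the measure $\mu_{\phi_\tau(p)}$ of the deformed set by a measure on $\phi_\tau(E)$ of total mass zero and energy $O(\tau^2)$. The same holds for $q$. So the deformed Green function equals the mutual energy of $(\phi_\tau)_*\mu_p$ and $(\phi_\tau)_*\mu_q$ up to $O(\tau^2)$, and this gives \eqref{schiffer}.

Extend $v$ to a $C^1$ function $V$ in the plane, supported in a fixed disk, with $|\bar\partial V(z)|\le C\|v\|_{C^{1+\alpha}}|\Im z|^\alpha$ (the pseudoanalytic extension \cite{Dy}). Let $g=G(\cdot,p)$ and $h=G(\cdot,q)$. By the Cauchy--Pompeiu formula,
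\[
\frac{v(x)-v(y)}{x-y}=-\frac1\pi\int_\bbC\frac{\bar\partial V(z)\,dA(z)}{(z-x)(z-y)},
\]
where $dA$ is the area measure. Since $|\int(z-x)^{-1}d\mu_p(x)|=|\nabla g(z)|$, we get
\begin{equation}\label{area}
|\dot G|\le\frac1\pi\int_\bbC|\bar\partial V|\,|\nabla g|\,|\nabla h|\,dA .
\end{equation}
Let $w(\tau)=\min(\tau,1/\tau)^\alpha$. By Harnack's inequality in the two half-planes, $|\Im z|^\alpha\le Cw(g(z)/g(i))$ on the support of $V$, and likewise for $h$. On a level curve $\{g=\tau\}$, the measure $\frac1{2\pi}|\nabla g|\,ds$ is the harmonic measure of $\{g>\tau\}$ at $p$. As $h$ is superharmonic in $\Omega$, the coarea formula gives
\[
\int_\bbC w\Big(\frac g{g(i)}\Big)\frac hg\,|\nabla g|^2dA\le2\pi h(p)\int_0^\infty w(\tau)\frac{d\tau}\tau=\frac{4\pi}\alpha G(p,q).
\]
The same bound holds with $g$ and $h$ interchanged. Now \eqref{dG} follows from \eqref{area} by the Cauchy--Schwarz inequality.

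In each half-plane $G_{f(E)}(z)$ is the Poisson integral of its boundary values. By \eqref{Gcomp} they are dominated by a continuous function that vanishes on $f(E)$. This proves regularity. The sum \eqref{widom} is the sum of the maxima of $G$ over the gaps, so its convergence is preserved. Finally, the density of $\omega(\cdot,p)$ at almost every $x\in E$ is
\[
\lim_{y\downarrow0}\frac{G(x+iy,p)}{\pi y}=\frac1{\pi^2}\int_{\bbR\setminus E}\frac{G(t,p)}{(x-t)^2}\,dt .
\]
So \eqref{wcomp} follows from \eqref{Gcomp}, with a larger $\kappa$.
\end{proof}

This proves Theorem \ref{thB}(i).

\section{Real functions of Smirnov class. Invariance of DCT}\label{s4}

For a system of intervals on a half-axis, the implication (i)$\Rightarrow$(ii) below is in \cite[Sect.~6]{Y11}. We denote by $\tilde u$ the conjugate function of $u$ with respect to the upper half-plane $\bbC_+$, defined up to an additive constant.

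\begin{theorem}\label{thR}
In a Widom domain the following are equivalent.
\begin{itemize}
\item[(i)] DCT fails.
\item[(ii)] There is a nonconstant symmetric function $F$ of Smirnov class such that $F_+$ is real and integrable on $E$.
\item[(iii)] There is a nonconstant real $u\in L^1(\bbR,\frac{dx}{1+x^2})$ such that $\tilde u\in\pi\bbZ$ a.e.\ for a suitable choice of the constant, $\int_Ee^u\,dx<\infty$, and for some $C\ge1$
\begin{equation}\label{major}
u(p)\le C\int_E(1+u^+)\,d\omega(\cdot,p)\qquad\text{for a.e. }p\in\bbR\setminus E .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). Take $h$ from Lemma \ref{ldual} with $X=\emptyset$. Formula \eqref{dual} with $F=H$ forces $h_+H_+=i|H_+|$ a.e. So $F=H(1-h^2)$ has $F_+=2\Re H_+$, and $A(F)=1-M^2\neq0$.

(ii)$\Rightarrow$(i). For a suitable $k\ge0$, the function $z^k(F-F(\infty))$ belongs to $E^1_0(\Omega)$ and has $A\ne0$. For this function the integral in \eqref{dct} vanishes.

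(ii)$\Rightarrow$(iii). By (W3), $F$ is of Smirnov class in $\bbC_+$. Let $F=\Theta O$ be its inner-outer factorization there. If $\Theta$ is constant, put $u=\log|F|$. Otherwise the functions $F(1\pm\Theta)^2/\Theta$ are outer, real a.e.\ on $\bbR$, and bounded there by $4|F|$. One of them is not constant, and we let $u$ be the logarithm of its modulus. In both cases \eqref{major} follows from (W3).

(iii)$\Rightarrow$(ii). By (W1) and Young's inequality, $u^+\in L^1(\omega)$. So the right side of \eqref{major} is a positive harmonic function $U$ in $\Omega$. Its boundary values from $\bbC_+$ are at least $u$ a.e.\ on $\bbR$. Hence the outer function $F=e^{u+i\tilde u}$ satisfies $\log|F|\le U$ in $\bbC_+$. It is real on $\bbR$ and bounded near every point of $\bar\bbR\setminus E$, so it extends to $\Omega$ by reflection. It is of Smirnov class by (W3).
\end{proof}

The two inequalities in (iii) involve only orders of magnitude. The smoothness in Theorem \ref{thB}(ii) is needed for the condition $\tilde u\in\pi\bbZ$.

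\begin{lemma}\label{lconj}
Let $f$ be a deformation of class $C^{2+\epsilon}$, $0<\epsilon<1$, and let $u\in L^1(\bbR,\frac{dx}{1+x^2})$. There is a bounded function $b$ such that $\tilde u\circ f$ is a conjugate function of $u\circ f+b$.
\end{lemma}

\begin{proof}
Pass to the circle, where $f$ becomes a $C^{2+\epsilon}$ diffeomorphism. For smooth $u$, a change of variable gives
\[
\tilde u(f(x))-\widetilde{u\circ f}(x)=\int_0^{2\pi}K(x,y)\,u(f(y))\,dy,\qquad
K=-\frac1\pi\,\partial_y\log\left|\frac{\sin\frac{f(x)-f(y)}2}{\sin\frac{x-y}2}\right|.
\]
The quotient of sines has no zeros and is of class $C^{1+\epsilon}$, so $K\in C^\epsilon$. By Kolmogorov's weak type inequality the identity extends to all $u\in L^1$. Its right side is in $C^\epsilon$. By Privalov's theorem it is, up to a constant, the conjugate of a $C^\epsilon$ function $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}(ii)]
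Both domains are of Widom type by Theorem \ref{thG}. Suppose that DCT fails for $f(E)$, and take $u$ from Theorem \ref{thR}(iii) for this set. By Lemma \ref{lconj} and \eqref{wcomp}, the function $u\circ f+b$ satisfies the same conditions for $E$. It is not constant, since its conjugate is not. So DCT fails for $E$.
\end{proof}

In the remaining sections we send the accumulation point to infinity. Let $\sE\subset\bbR\setminus\{0\}$ be a union of disjoint compact intervals, called \emph{bands}, which accumulate only at infinity. Put $E=\{0\}\cup\{1/t:t\in\sE\}$.

\begin{lemma}\label{lentire}
Let $\bar\bbC\setminus E$ be of Widom type. DCT fails if and only if there is an entire function $F\not\equiv0$ of Smirnov class in $\bbC\setminus\sE$ with $\int_\sE|F(t)|\,dt/|t|<\infty$.
\end{lemma}

\begin{proof}
If $F$ is such a function, then $F(1/z)/z$ is nonconstant, is of Smirnov class by (W2), and has equal integrable boundary values on the two sides of $E$. It violates DCT as in the proof of (ii)$\Rightarrow$(i).

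Conversely, let $F_1$ be as in Theorem \ref{thR}(ii). Let $\psi$ be the Joukowski map of an annulus onto a small neighborhood of an interval of $E$, with the interval removed. Then $(F_1\circ\psi)\psi'$ is of Smirnov class with integrable boundary values, so it is in $H^1$ of the annulus. Hence Cauchy's formula applies to $F_1$ in this neighborhood. The two sides of the interval cancel, so $F_1$ is analytic across it. Take $F(z)=(F_1(1/z)-F_1(\infty))/z$.
\end{proof}

\section{No DCT: a Widom domain generated by an entire function}\label{s5}

We construct $\sE$ together with an entire function $F_*$. The bands come in widely separated blocks, and they are about as long as the integrability of $F_*$ permits. The number of zeros of $F_*$ per band goes down by one from each block to the next, until it reaches zero; then the process restarts. This choice makes the failure of DCT critical, as we shall see in Sect.~\ref{s6}.

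\subsection*{The construction}

The block number $i\ge1$ has an inner radius $R_i$, an outer radius $L_i$, and a \emph{factor}. The factor is a polynomial equal to $1$ at the origin, with real zeros in $R_i\le|t|\le L_i$. We denote by $P_i$ the product of the factors of the preceding blocks, and put
\[
n_i=\deg P_i,\qquad\beta_i=1+1/i,\qquad\eta_i=L_i^{-1/\beta_i^2}.
\]
The number $R_1$ is a large absolute constant, and always $R_{i+1}\ge L_i^4$. Therefore $\eta_{i+1}\le\eta_i/2$ and
\begin{equation}\label{Pi}
|t|^{n_i/2}\le|P_i(t)|\le|t|^{n_i},\qquad|t|\ge R_i .
\end{equation}
The blocks are grouped into \emph{stages}. A stage consists of one thick block, followed by thin blocks of multiplicities $N,N-1,\dots,1,0$.

\emph{A thick block} has the single band $[R_i,2R_i]$, and $L_i=2R_i$. Its factor is $T_K(3-2z/R_i)/T_K(3)$, where $T_K$ is the Chebyshev polynomial and $K$ is the least integer with $T_K(3)\ge R_i^2|P_i(2R_i)|$. Thus $6\le K\le C(n_i+2)\log R_i$. For $i>1$ we take $R_i\ge(2L_{i-1})^{n_i}$, and so large that the logarithm of the factor has modulus at most $2^{-i}$ for $|z|\le L_{i-1}^2$.

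\emph{A thin block} of multiplicity $N_i$ has the \emph{nodes} $\lambda=\pm R_ik^{\beta_i}$, $1\le k\le\ell_i$, so that $L_i=R_i\ell_i^{\beta_i}$. Its factor is $q_i^{N_i}$, where $q_i(z)=\prod_\lambda(1-z/\lambda)$. We put
\[
\begin{aligned}
R_i&=L_{i-1}^4e^{n_i},&\quad N_i&=\lfloor n_i/6\rfloor-1&\quad&\text{for the first thin block of a stage},\\
R_i&=L_{i-1}^4,& N_i&=N_{i-1}-1&&\text{for the other thin blocks}.
\end{aligned}
\]
In all cases $N_i+1\le n_i/6$, $N_i\le\log R_i$, and $n_i\le R_i$. The band of a node $\lambda$ is $\{t:|t-\lambda|\le\delta_\lambda|\lambda|\}$, where
\begin{equation}\label{delta}
\delta_\lambda^{N_i+1}B_\lambda^{N_i}|P_i(\lambda)|=\lambda^{-2},\qquad B_\lambda=|\lambda q_i'(\lambda)| .
\end{equation}

We have $|1-x^{\beta_i}|\ge\max(1,x^{1/i})\,|1-x|$ for $x>0$, and $\prod_{l\ge1,\,l\ne k}|1-k^2/l^2|=1/2$. So, whatever $\ell_i$ is, the node with index $k$ satisfies
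\begin{equation}\label{Bl}
B_\lambda\ge2\prod_{l\ge1,\,l\ne k}\big|1-(k/l)^{2\beta_i}\big|\ge(k^k/k!)^{2/i}\ge4^{(k-1)/i}.
\end{equation}
Together with \eqref{Pi} this gives $\delta_\lambda\le|\lambda|^{-3}$.

It remains to choose $\ell_i$. If $N_i\ge1$, we take it so large that
\begin{equation}\label{long}
e^{\ell_i\eta_i}\;4^{\frac{k-1}{(i+1)N_i}}\ge(L_i^4k^2)^{n_i+2}\qquad\text{for all }k\ge1 .
\end{equation}
This is possible because $\ell_i\eta_i=R_i^{-1/\beta_i^2}\ell_i^{1-1/\beta_i}$ grows as a positive power of $\ell_i$, while $R_i$, $n_i$ and $N_i$ are already fixed.

If $N_i=0$, the block ends a stage, say the $j$-th. Let $\sE_j$ be the union of the bands of the first $j$ stages, and $F_j$ the product of their factors. Put $d_j=\deg F_j=n_i$, $r_j=L_i^2$ and $g_j=G_{\sE_j}(\cdot,\infty)$. We take $\ell_i$ so large that
\begin{equation}\label{last}
\ell_i\ge jd_j,\qquad d_j\,g_j(0)\le1/j .
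\end{equation}
This is also possible. Indeed, now $\delta_\lambda\ge|\lambda|^{-d_j-2}$, and $\delta_\lambda$ does not depend on $\ell_i$. The block with $\ell_i=\infty$ has such a band in every large dyadic annulus, so infinity is a regular point for it by Wiener's criterion. Hence $g_j(0)\to0$ as $\ell_i\to\infty$.

Put $t_I=R_i$ for a thick band $I$, and $t_I=|\lambda|$ for the band of a node. As a last step, we move the right end of every band $I$ to the right by $\tau_I|I|/t_I$. The parameters $\tau_I\in[0,1]$ are arbitrary and will serve only to make the frequencies independent. From now on $I$, $\sE_j$ and $g_j$ refer to the enlarged bands; \eqref{last} remains true. We set $\sE=\bigcup_j\sE_j$ and $F_*=\lim F_j$.

\subsection*{Estimates}

Below, the constants do not depend on the band, block or stage. For a thin block,
\begin{equation}\label{tailq}
|\log q_l(z)|\le4/R_l,\qquad|z|\le L_{l-1}^2 .
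\end{equation}
Therefore $F_*$ is entire, and
\begin{equation}\label{tail}
|\log(F_*/P_{i+1})(z)|\le1,\qquad|z|\le L_i^2 .
\end{equation}
The nodes are at distance at least $1$ from each other, and $\sum1/|\lambda|\le\sum2(i+1)/R_i\le1$. So, summing over all nodes,
\begin{equation}\label{sep}
\sum_{\mu\ne\lambda}\frac1{|\lambda-\mu|}\le C|\lambda| .
\end{equation}

Let $\sigma_I$ be the arcsine distribution on $I$. The $|I|/2$-neighborhood of $I$ contains no other band and none of the points $0,r_1,r_2,\dots$ The Joukowski map and the boundary Harnack inequality in an annulus give
\begin{equation}\label{arcsine}
\omega(dt,p)\asymp\omega(I,p)\,\sigma_I(dt)\quad\text{on }I,\qquad p\in\{0,r_1,r_2,\dots\},
\end{equation}
both for $\omega=\omega_\sE$ and for $\omega=\omega_j:=\omega_{\sE_j}$.

\begin{lemma}\label{lband}
For every band $I$,
\[
|I|\max_I|F_*|\le\frac C{t_I},\qquad\int_I\log^-\big(|I|\,|F_*|\big)\,d\sigma_I\le C\log t_I .
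\]
\end{lemma}

\begin{proof}
By \eqref{tail} we may replace $F_*$ with $P_{i+1}$, where $i$ is the number of the block.

On the band of a node, $|t-\lambda|\le2\lambda^{-2}$. By \eqref{sep}, $q_i(t)=q_i'(\lambda)(t-\lambda)e^{O(1/|\lambda|)}$ there. Since $N_i\le\log|\lambda|$ and $n_i\le|\lambda|$, \eqref{delta} gives
\[
|I|\,|P_{i+1}(t)|\asymp\frac{|s|^{N_i}}{|\lambda|},\qquad s=\frac{t-\lambda}{\delta_\lambda|\lambda|}\in\Big[-1,1+\frac2{|\lambda|}\Big].
\]
Both claims follow, because $\int\log^-|s|\,d\sigma_I\le\log2$.

On a thick band we have $n_i\le\log R_i$ and
\[
3^{-n_i}\le\Big|\frac{P_i(t)}{P_i(2R_i)}\Big|\le C,\qquad\frac16\le\frac{R_i^2\,|P_i(2R_i)|}{T_K(3)}\le1 .
\]
Moreover, $|T_K(3-2t/R_i)|\le T_K(1+2/R_i)\le C$, and the $\sigma_I$-mean of $\log^-|T_K(3-2t/R_i)|$ is at most $\log2$. Again both claims follow.
\end{proof}

Put $\Lambda_I=\log^+(1/|I|)+\log t_I$.

\begin{lemma}\label{lent}
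For $p\in\{0,r_1,\dots,r_j\}$,
\[
\sum_{I\subset\sE_j}\Lambda_I\,\omega_j(I,p)\le C\big(1+\log^+|p|+\log^+|F_*(p)|\big).
\]
\end{lemma}

\begin{proof}
The zeros of $F_j$ lie in $\sE_j$, so
\begin{equation}\label{uj}
u_j(z):=\int\log|F_j|\,d\omega_j(\cdot,z)=\log|F_j(z)|-d_jg_j(z)\le\log|F_j(z)| .
\end{equation}
Similarly,
\[
\int\log|t|\,\omega_j(dt,z)=\log|z|+G_{\sE_j}(z,0)-g_j(z)\le\log|z|+G_{\sE_1}(z,0)\le\log^+|z|+C .
\]
By Lemma \ref{lband} and \eqref{arcsine},
\[
\int_I\log|F_*|\,d\omega_j(\cdot,p)\ge(\Lambda_I-C\log t_I)\,\omega_j(I,p).
\]
It remains to sum over $I$ and to use \eqref{tail} to pass between $F_j$ and $F_*$.
\end{proof}

Since $\omega_\sE\le\omega_l$ on $\sE_l$ for every $l$, and $|F_*(r_j)|\le e\,r_j^{d_j}$, we obtain
\begin{equation}\label{ent}
\sum_I\Lambda_I\,\omega_\sE(I,0)<\infty,\qquad\sum_I\Lambda_I\,\omega_\sE(I,r_j)\le Cd_j\log r_j .
\end{equation}

\begin{proposition}\label{pno}
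For $E=\{0\}\cup\{1/t:t\in\sE\}$, the domain $\bar\bbC\setminus E$ is of Widom type and DCT fails in it.
\end{proposition}

\begin{proof}
The thick bands make the origin a regular point, by Wiener's criterion. Let $E_j=\{1/t:t\in\sE_j\}$, and let $\rho_j$ be the density of $\omega_{E_j}$. Then $\pi\rho_j(x)=\prod|x-c|\big/\prod|x-e|^{1/2}$, where $c$ runs over the critical points and $e$ over the ends of the intervals. Integrating the logarithm, we find
\[
\sum_cG_{E_j}(c)=\int\log(\pi\rho_j)\,d\omega_{E_j}+\log\operatorname{cap}E_j .
\]
The image of a band $I$ has length comparable to $|I|/t_I^2$. By \eqref{arcsine} it contributes at most $C\Lambda_I\,\omega_j(I,0)$ to the integral. So by Lemma \ref{lent} the sums on the left are bounded. Every gap of $E$ is a gap of $E_j$ for large $j$, and $G_E\le G_{E_j}$. This proves \eqref{widom}.

The function $u_j$ in \eqref{uj} is bounded above by $\log\max_{\sE_j}|F_j|$. By the choice of the next thick block, this is at most $\log t_I$ for every band $I\not\subset\sE_j$. On a band $I\subset\sE_j$ we have $u_j\le\Lambda_I+C$ by Lemma \ref{lband} and \eqref{tail}. The maximum principle gives
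\[
u_j(z)\le C+\sum_I\Lambda_I\,\omega_\sE(I,z),\qquad z\in\bbC\setminus\sE .
\]
By \eqref{last} and Harnack's inequality, $d_jg_j\to0$ in $\bbC\setminus\sE$, so $u_j\to\log|F_*|$. Hence $F_*$ is of Smirnov class by \eqref{ent} and (W3). Finally, $\int_\sE|F_*|\,dt/|t|\le C\sum t_I^{-2}<\infty$, and Lemma \ref{lentire} applies.
\end{proof}

\section{DCT after a small deformation}\label{s6}

Take smooth functions $0\le\chi_i\le1$, equal to $1$ on $[R_i/2,2L_i]$ and to $0$ outside $[R_i/4,4L_i]$, whose first two derivatives with respect to $\log t$ are uniformly bounded. Their supports are disjoint and do not contain the points $r_j$. Define $f_\nu(0)=0$ and
\[
f_\nu(x)=x\exp\Big(\sum_{i\ge\nu}\eta_i\,\chi_i(1/|x|)\Big).
\]
On the support of the $i$-th term, $|f_\nu'-1|\le C\eta_i$ and $|f_\nu''|\le C\eta_iL_i$. So $f_\nu$ is a deformation, and for every $\alpha<1$
\[
\|f_\nu-\mathrm{id}\|_{C^{1+\alpha}}\le C\sum_{i\ge\nu}L_i^{\alpha-1/\beta_i^2}\to0,\qquad\nu\to\infty .
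\]
In the variable $t=1/x$, the map multiplies the block number $i\ge\nu$ by $\theta_i=e^{-\eta_i}$. We fix $\nu$ and denote the images of $\sE$, $I$ and $\lambda$ by $\sE'$, $I'$ and $\lambda'$.

Consider a stage $j$ all of whose blocks have numbers $i\ge\nu$. For each node $\lambda$ of this stage, choose any point $y_\lambda$ with $|y_\lambda-\lambda'|\le\delta_\lambda|\lambda'|$, and put $Q(z)=\prod_\lambda(1-z/y_\lambda)$. The next lemma is the only place where the deformation helps.

\begin{lemma}\label{lQ}
For every node of the stage, $\delta_\lambda|y_\lambda Q'(y_\lambda)|\ge c|\lambda|^{-14}$.
\end{lemma}

\begin{proof}
We have $|y_\lambda Q'(y_\lambda)|=\prod_{\mu\ne\lambda}|1-y_\lambda/y_\mu|$ and $|y_\mu-\mu'|\le\mu^{-2}$. The estimate \eqref{sep} also holds for the points $\lambda'$. So replacing every $y_\mu$ with $\mu'$ changes this product by a bounded factor, and we may assume that $y_\mu=\mu'$. Then, for a node $\lambda$ of the block $i$,
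\[
|\lambda'Q'(\lambda')|=B_\lambda\prod_{l\ne i}|q_l(\theta_i\lambda/\theta_l)|,
\]
where $l$ runs over the thin blocks of the stage. The factors with $l<i$ are at least $1$. The product of those with $l>i$ is at least $1/2$ by \eqref{tailq}. By \eqref{delta},
\begin{equation}\label{dB}
\delta_\lambda B_\lambda=\Big(\frac{B_\lambda}{\lambda^2|P_i(\lambda)|}\Big)^{\frac1{N_i+1}}.
\end{equation}

In the first thin block of the stage $n_i\le12(N_i+1)$. So $\delta_\lambda B_\lambda\ge|\lambda|^{-14}$ by \eqref{Pi}, as required.

In any other thin block, $P_i=P_{i-1}q_{i-1}^{N_i+1}$ and $|\lambda|\le L_{i-1}^4k^2$, where $k$ is the index of the node. Now \eqref{dB}, \eqref{Bl} and the condition \eqref{long} for the block $i-1$ give
\[
\delta_\lambda B_\lambda|q_{i-1}(\lambda)|\ge B_\lambda^{1/N_{i-1}}|\lambda|^{-n_{i-1}-2}\ge e^{-\ell_{i-1}\eta_{i-1}}.
\]
On the other hand, $\theta:=\theta_i/\theta_{i-1}\ge e^{\eta_{i-1}/2}$, and $\theta^2x-1\ge\theta^2(x-1)$. Applying this with $x=\lambda^2/\mu^2>1$ to each pair of zeros $\pm\mu$ of $q_{i-1}$, we get
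\[
|q_{i-1}(\theta\lambda)|\ge e^{\ell_{i-1}\eta_{i-1}}|q_{i-1}(\lambda)| .
\]
Thus $\delta_\lambda|\lambda'Q'(\lambda')|\ge1/2$.
\end{proof}

\begin{proposition}\label{pyes}
The domain $\bar\bbC\setminus f_\nu(E)$ is of Widom type with DCT.
\end{proposition}

\begin{proof}
It is of Widom type by Theorem \ref{thG}. Suppose that DCT fails, and let $F$ be the entire function given by Lemma \ref{lentire} for $\sE'$. The thick bands give $\int_{\sE'}dt/|t|=\infty$, so $F$ is not a polynomial. It is of Smirnov class in both half-planes, hence of zero exponential type by Krein's theorem \cite[Lecture 16]{Le}. Therefore it has infinitely many zeros. Dividing $F$ by a polynomial preserves the Smirnov class, so we may assume that
\begin{equation}\label{norm}
F(0)\ne0,\qquad\int_{\sE'}|F(t)|\,|t|^{13}\,dt\le1 .
\end{equation}

We first estimate $F$ on the circles $|z|=r_j$. The arcsine density belongs to $L\log L$, so \eqref{norm} and Young's inequality give $\int_{I'}\log^+|F|\,d\sigma_{I'}\le\Lambda_I+C$. The estimate \eqref{arcsine} holds for $\sE'$ as well. The deformation fixes $r_j$, so \eqref{wcomp} and \eqref{ent} yield
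\[
\int\log^+|F|\,d\omega_{\sE'}(\cdot,r_j)\le C\sum_I\Lambda_I\,\omega_\sE(I,r_j)\le Cd_j\log r_j .
\]
The annulus $r_j/2<|z|<2r_j$ does not meet $\sE'$. By (W3) and Harnack's inequality,
\begin{equation}\label{circle}
|F(z)|\le r_j^{Cd_j},\qquad|z|=r_j .
\end{equation}

We now use Lagrange interpolation, as is usual in the Bernstein approximation problem (see, e.g., \cite{BS}). Let $j$ be large. In the definition of $Q$, choose each $y_\lambda$ so that $|F(y_\lambda)|$ does not exceed the mean of $|F|$ over the interval $|t-\lambda'|\le\delta_\lambda|\lambda'|$. By the residue theorem,
\[
F(0)=\frac1{2\pi i}\oint_{|z|=r_j}\frac{F(z)}{Q(z)}\frac{dz}z-\sum_\lambda\frac{F(y_\lambda)}{y_\lambda Q'(y_\lambda)} .
\]
On the circle every linear factor of $Q$ has modulus at least $r_j^{1/4}$. By \eqref{last} there are at least $2jd_j$ such factors. So by \eqref{circle} the integral tends to zero as $j\to\infty$. By Lemma \ref{lQ}, the sum is bounded by a constant times the integral of $|F(t)|\,|t|^{13}$ over the bands $I'$ of the $j$-th stage, and this also tends to zero. Thus $F(0)=0$, which contradicts \eqref{norm}.
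\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}(iii)]
In view of Propositions \ref{pno} and \ref{pyes}, it remains to check the two additional hypotheses of Theorem \ref{known} for $E$.

Because of the thick bands, $E$ is weakly homogeneous. By a theorem of Poltoratski and Remling \cite{PR}, reflectionless measures on such a set are absolutely continuous. So all $J\in J(E)$ have purely absolutely continuous spectrum.

Fix a nontrivial finite integer combination of the frequencies. It is the value at infinity of the solution of a Dirichlet problem whose data are constant on each interval of $E$, take finitely many values, and are not identically constant. This value is a Borel function of the parameters $\{\tau_I\}$, being the limit of the corresponding values for $E_j$. Choose a band $I$ on which the data are maximal. By the maximum principle the value is strictly increasing in $\tau_I$. By Fubini's theorem it is an integer only for a null set of parameters with respect to the product of Lebesgue measures. There are countably many combinations, so the frequencies are independent for almost every choice of $\{\tau_I\}$.
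\end{proof}

\end{document}
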